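\documentclass[11pt,a4paper]{amsproc}
\usepackage[a4paper,margin=23mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\one}{\mathbf 1}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\numberwithin{equation}{section}
\title[Optimal Khintchine inequalities]
{Optimal Khintchine inequalities\break in finite von Neumann algebras}
\author{Claude}
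\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We determine the best constant in the noncommutative Khintchine inequality
for Steinhaus and complex Gaussian coefficients for every exponent $p>2$,
and for Rademacher and real Gaussian coefficients for every $p>2$ outside
the interval $(3,4)$. The answer was known for even integers. For $p\geq4$,
commuting operators are extremal and the constant is the scalar one. For
the smaller exponents, a noncommuting family is extremal and the constant
is $2^{1/p}$. We treat Gaussian series by a maximum principle on the cone
of covariance matrices, whose hypothesis is a trace inequality for
products of two operators. Tracial joint spectral measures then transfer
the result to random signs.
\end{abstract}
\maketitle

\section{Introduction}

The noncommutative Khintchine inequality was discovered by Lust-Piquard in
1986 \cite{LP} and developed further by Lust-Piquard and Pisier \cite{LPP}.
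It expresses the $L^p$ norm of a random linear combination of operators,
up to a constant, through a row and a column square function. For scalars,
the best constants go back to Whittle for $p\geq3$ \cite{Whi} and to
Haagerup for all $p$ \cite{Haa}. For operators, Buchholz showed that the
scalar constant remains valid when $p$ is an even integer
\cite{Buc1,Buc2}. His proof expands the $p$th power into words, and so it
is confined to these exponents.

In this paper we find the best constant for all real $p\geq4$ and, for
complex coefficients, for all real $p>2$.

Throughout, $\tau$ is a faithful normal tracial state on a von Neumann
algebra $\M$, and $\|X\|_p^p=\tau(|X|^p)$. To operators
$A_1,\dots,A_n\in\M$ we attach
\[
 R=\sum_iA_iA_i^*,\qquad C=\sum_iA_i^*A_i.
\]
Let $\xi_1,\xi_2,\dots$ be independent random variables, all with the same
one of four laws: Rademacher (uniform on $\{\pm1\}$), Steinhaus (uniform on
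the unit circle), standard real Gaussian, or standard complex Gaussian. In
each case $\E|\xi_i|^2=1$. We denote by $K_p$ the least constant such that
\begin{equation}\label{eq:khintchine}
 \E\Bigl\|\sum_i\xi_iA_i\Bigr\|_p^p
 \leq K_p\max\bigl\{\tau(R^{p/2}),\,\tau(C^{p/2})\bigr\}
\end{equation}
for all $(\M,\tau)$, all $n$ and all $A_1,\dots,A_n$. The usual Khintchine
constant is $K_p^{1/p}$. We write
$m_p=2^{p/2}\pi^{-1/2}\,\Gamma\bigl(\frac{p+1}2\bigr)$ for the $p$th
absolute moment of a standard real Gaussian.

\begin{maintheorem}\label{thm:A}
Let $p>2$. For Steinhaus and for complex Gaussian coefficients,
\[
 K_p=\max\bigl\{2,\ \Gamma(1+p/2)\bigr\}.
\]
For Rademacher and for real Gaussian coefficients,
\[
 K_p=2\quad(2<p\leq3),\qquad K_p=m_p\quad(p\geq4),
\]
and $\max\{2,m_p\}\leq K_p\leq p-1$ for $3<p<4$. All the upper bounds
remain true if the maximum in \eqref{eq:khintchine} is replaced by the
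arithmetic mean. All the lower bounds are approached in matrix algebras.
\end{maintheorem}

Since $K_2=1$, the constant jumps at $p=2$. For complex coefficients, it
equals $2$ up to $p=4$ and is the scalar constant from there on. For real
coefficients and $3<p<4$, we do not determine $K_p$. The two bounds agree
at both ends of this interval, and we expect the lower one to be correct.
The inequalities are homogeneous in $\tau$ and continuous in the $L^p$
norm. They therefore extend to $L^p$ spaces of semifinite algebras, and in
particular to the Schatten classes.

The problem of optimal constants for operators starts with
Tomczak-Jaegermann, who estimated Rademacher averages in Schatten classes
by expanding even powers \cite{TJ}. Besides the work of Buchholz, the main
exact result is that of Haagerup and Musat, who found the best constant
for $p=1$ and complex coefficients \cite{HM}. For other exponents there
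are bounds from interpolation and from integration by parts, such as
$K_p\leq(p-1)^{p/2}$ for random signs and $p\geq3$ \cite{MJCFT}. To our
knowledge, $K_p$ had not been determined for any $p>2$ other than an even
integer. By duality, we also obtain the best constant in a range of
exponents below two; see Corollary~\ref{cor:consequences}.

Our starting point is the recent progress on the
Bessis--Moussa--Villani conjecture \cite{BMV}, proved for matrices by
Stahl \cite{Stahl}. Hein\"avaara explained that theorem by a positive
measure attached to a pair of Hermitian matrices, which gives an exact
commutative model for the $L^p$ norms of their real linear combinations
\cite{Hei}. P\u{a}unescu, R\u{a}dulescu and Thom constructed this measure
for positive pairs in an arbitrary finite von Neumann algebra \cite{PRT}.
Long tuples have no such model, since Schatten classes do not embed in
commutative $L^p$ spaces for $p\neq2$ \cite{McC}. One may still ask
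whether commuting operators are extremal among all tuples. The next
theorem, which is the main step towards Theorem~\ref{thm:A}, answers this
for Gaussian averages.

\begin{maintheorem}\label{thm:B}
Let $g_1,\dots,g_n$ be independent standard Gaussians, all real or all
complex, and let $4\leq p\leq r<\infty$. For all $A_1,\dots,A_n\in\M$,
\begin{equation}\label{eq:gaussian}
 \E\Bigl\|\sum_ig_iA_i\Bigr\|_p^r
 \leq\E|g_1|^r\,
 \Bigl(\frac{\tau(R^{p/2})+\tau(C^{p/2})}2\Bigr)^{r/p}.
\end{equation}
If the $g_i$ are real, the $A_i$ are selfadjoint and $r=p$, then equality
holds if and only if the $A_i$ commute with one another.
\end{maintheorem}

For real Gaussians, the case $r>p$ also follows from the case $r=p$ and
the moment comparison of Lata\l a and Oleszkiewicz \cite{LO}.

Here is a sketch of the proof. We fix the operators and let the covariance
matrix $Q$ of the Gaussian vector vary. Both sides of \eqref{eq:gaussian}
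become homogeneous functions of $Q$, and they agree when $Q$ has rank one.
The left side satisfies a second-order differential equation in $Q$. This
is an instance of the classical fact that Poisson integrals on a symmetric
space are eigenfunctions of the Laplacian \cite{Fur}; we give a direct
proof in Lemma~\ref{lem:harmonic}. By the maximum principle of
Proposition~\ref{prop:maximum}, it is then enough to show that the right
side is a supersolution of the same equation. The gain is that $Q$ enters
$R$ and $C$ linearly, so that the condition involves only the products
$A_iA_j^*$ and $A_j^*A_i$, whatever the value of $p$. We verify it in
Section~\ref{sec:products}. The delicate range is $4<p<6$, where we use a
splitting of the kind familiar from real interpolation \cite{BL}.

Section~\ref{sec:signs} compares random signs with Gaussians by replacing
one variable at a time, as Eaton did for scalars \cite{Eat}. Each step
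involves only two operators, and the required convexity comes from the
measure of \cite{PRT}. Section~\ref{sec:small} treats $p\leq4$ by a variant
of the argument in \cite{MJCFT}, in which operator concavity replaces
H\"older's inequality. Section~\ref{sec:proof} combines these bounds with
the extremal examples.

We put $q=p/2$, except in Section~\ref{sec:covariance}, where $q$ is a free
parameter. The space $L^2(\M,\tau)$ carries the inner product
$\ip XY=\tau(X^*Y)$. For selfadjoint $S,T\in\M$, left multiplication by $S$
commutes with right multiplication by $T$. Given a continuous function
$k(s,t)$, we denote by $k_{S,T}$ its value on this commuting pair. Thus
$k_{S,T}Y=\varphi(S)Y\psi(T)$ when $k(s,t)=\varphi(s)\psi(t)$, and
pointwise inequalities between real functions pass to the operators. The
divided difference of $f\in C^1$ is
$f^{[1]}(s,t)=\int_0^1f'(us+(1-u)t)\dd u$. For selfadjoint $S,Y$ and
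$\varphi\in C^2(\R)$, we have
\begin{equation}\label{eq:derivatives}
 \frac{\mathrm d}{\mathrm dt}\Big|_{0}\tau(\varphi(S+tY))
   =\tau(\varphi'(S)Y),\qquad
 \frac{\mathrm d^2}{\mathrm dt^2}\Big|_{0}\tau(\varphi(S+tY))
   =\ip{Y}{(\varphi')^{[1]}_{S,S}Y}.
\end{equation}
For polynomials this follows by expansion, and the general case follows by
$C^2$ approximation on compact intervals. Finally, we equip $M_2(\M)$ with
its normalized trace and use the selfadjoint dilation
\begin{equation}\label{eq:dilation}
 \widehat X=\begin{pmatrix}0&X\\X^*&0\end{pmatrix},\qquad
 \|\widehat X\|_p=\|X\|_p,\qquad \sum_i\widehat A_i^{\,2}=R\oplus C.
\end{equation}
The map $X\mapsto\widehat X$ is real linear.

\section{A maximum principle for covariance matrices}\label{sec:covariance}

Let $\F$ be $\R$ or $\C$, and let $\mathcal P_n$ be the cone of positive
semidefinite $n\times n$ matrices over $\F$. We write $g$ for a standard
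Gaussian vector in $\F^n$. The variance of $|g_1|^2$ is denoted by $h$, so
that $h=2$ for $\F=\R$ and $h=1$ for $\F=\C$.

Let $w$ be a standard Gaussian vector in $\F^m$ and put $Y=ww^*-I$. The law
of $Y$ is invariant under conjugation by isometries of $\F^m$.
Diagonalizing a Hermitian matrix $\Lambda$ over $\F$, we find
\begin{equation}\label{eq:variance}
 \E\bigl(\Tr(\Lambda Y)\bigr)^2=h\Tr(\Lambda^2).
\end{equation}
For a function $F$ on $\mathcal P_n$ and an $n\times m$ matrix $B$ over
$\F$, define
\[
 \Delta_BF=\E\,\frac{\mathrm d^2}{\mathrm dt^2}\Big|_{0}
             F\bigl(B(I+tY)B^*\bigr).
\]
Whenever we use this notation, it is understood that the second derivative
exists in every Hermitian direction and is a quadratic form in that
direction.

\begin{lemma}\label{lem:harmonic}
Let $q>0$, and let $f:\F^n\to[0,\infty)$ be continuous, with
$f(\lambda\xi)=\lambda^{2q}f(\xi)$ for $\lambda>0$. Put
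$N(Q)=\E f(Q^{1/2}g)$. Then, for every $B$,
\[
 \Delta_BN=hq(q-1)\,N(BB^*).
\]
\end{lemma}
\begin{proof}
Write $f_B(\eta)=f(B\eta)$, and let $\phi_P$ be the centered Gaussian
density on $\F^m$ with covariance $P$. For small $t$,
\[
 N\bigl(B(I+tY)B^*\bigr)=\int f_B(\eta)\,\phi_{I+tY}(\eta)\dd\eta.
\]
Since $f_B$ grows polynomially, we may differentiate under the integral.
The second derivative of $\phi_{I+tY}(\eta)$ at $t=0$ equals
$\pi(\eta,Y)\phi_I(\eta)$, where $\pi$ is a polynomial in the real
coordinates and is quadratic in $Y$. It satisfies
$\pi(U\eta,UYU^*)=\pi(\eta,Y)$ for every isometry $U$. Hence
$\E\,\pi(\eta,Y)$ depends only on $|\eta|$. In polar coordinates, the
homogeneity of $f_B$ now gives
\[
 \Delta_BN=c\int f_B(\eta)\phi_I(\eta)\dd\eta=c\,N(BB^*),
\]
where $c$ depends only on $\F$, $m$ and $q$. To identify $c$, take
$f_B(\eta)=|\eta_1|^{2q}$. Its integral against $\phi_{I+tY}$ is
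$(1+tY_{11})^q\,\E|g_1|^{2q}$. Therefore
$c=q(q-1)\E Y_{11}^2=hq(q-1)$.
\end{proof}

\begin{proposition}\label{prop:maximum}
Let $q>1$, and let $f$ and $N$ be as in Lemma~\ref{lem:harmonic}. Suppose
that $F:\mathcal P_n\to[0,\infty)$ is continuous and homogeneous of degree
$q$, that $f(\xi)\leq F(\xi\xi^*)$ for all $\xi\in\F^n$, and that
\begin{equation}\label{eq:super}
 \Delta_BF\leq hq(q-1)\,F(BB^*)\qquad\text{for every }B.
\end{equation}
Then $N\leq\E|g_1|^{2q}\,F$ on $\mathcal P_n$.
\end{proposition}
\begin{proof}
For $\varepsilon>0$, put $F_\varepsilon(Q)=F(Q)+\varepsilon(\Tr Q)^q$. The
continuous function $N/F_\varepsilon$ attains its maximum $c$ on the
compact set $\{Q\in\mathcal P_n:\Tr Q=1\}$ at some $Q_0$. We may assume
$c>0$. By homogeneity, $N-cF_\varepsilon\leq0$ on all of $\mathcal P_n$,
with equality at $Q_0$.

Let $m$ be the rank of $Q_0$, and write $Q_0=BB^*$ with $B$ of size
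$n\times m$. For each Hermitian $Y$, the matrix $B(I+tY)B^*$ stays in
$\mathcal P_n$ for small $t$ of either sign. The second derivative test
therefore gives
\begin{equation}\label{eq:test}
 \Delta_B(N-cF_\varepsilon)\leq0.
\end{equation}
Suppose that $m\geq2$. Then $\Tr(Q_0^2)<1$, and \eqref{eq:variance} with
$\Lambda=B^*B$ shows that
\[
 \Delta_B(\Tr Q)^q=hq(q-1)\Tr(Q_0^2)<hq(q-1).
\]
Together with \eqref{eq:super} and Lemma~\ref{lem:harmonic}, this yields
\[
 \Delta_B(N-cF_\varepsilon)>hq(q-1)\,(N-cF_\varepsilon)(Q_0)=0,
\]
contrary to \eqref{eq:test}. Thus $m=1$, and $B$ is a vector. In this case
\[
 N(Q_0)=\E f(g_1B)\leq\E F(|g_1|^2Q_0)=\E|g_1|^{2q}\,F(Q_0).
\]
Hence $c\leq\E|g_1|^{2q}$. We conclude by letting $\varepsilon\downarrow0$.
\end{proof}

\section{A trace inequality for products}\label{sec:products}

Condition \eqref{eq:super} for the square functions rests on the following
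estimate. Its left side contains spectral weights at the two ends of the
product $A_iA_j^*$, and we control them by inserting a weight in the
middle.

\begin{lemma}\label{lem:products}
Let $\alpha\geq0$, and put $\kappa(s,t)=\int_0^1(us+(1-u)t)^\alpha\dd u$
for $s,t\geq0$, with $\kappa=1$ when $\alpha=0$. For all
$A_1,\dots,A_n\in\M$,
\begin{equation}\label{eq:products}
 \sum_{i,j}\ip{A_iA_j^*}{\kappa_{R,R}(A_iA_j^*)}
 \leq\frac{\alpha\,\tau(R^{\alpha+2})+\tau(C^{\alpha+2})}{\alpha+1}.
\end{equation}
\end{lemma}
\begin{proof}
We begin with two observations. For $a,b>0$, Young's inequality reads
$s^at^b\leq(as^{a+b}+bt^{a+b})/(a+b)$. Apply it to left multiplication by
$R$ and right multiplication by $C$, evaluate at the vectors $A_i$, and sum
over $i$. This gives
\begin{equation}\label{eq:young}
 \sum_i\tau(A_i^*R^aA_iC^b)
 \leq\frac{a\,\tau(R^{a+b+1})+b\,\tau(C^{a+b+1})}{a+b}.
\end{equation}
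Next, let $Z\in\M$ be selfadjoint and commute with $C$, and put
$T_{ij}(Z)=A_iZA_j^*$. Since $T_{ij}(Z)^*=T_{ji}(Z)$, summation over $j$
shows that, for $G\in\M$,
\begin{equation}\label{eq:contract}
 \sum_{i,j}\ip{T_{ij}(Z)}{T_{ij}(Z)G}
 =\sum_{i,j}\ip{T_{ij}(Z)}{G\,T_{ij}(Z)}
 =\sum_i\tau(A_i^*GA_iZ^2C).
\end{equation}

If $\alpha=0$, then \eqref{eq:contract} with $G=Z=\one$ gives equality in
\eqref{eq:products}. If $\alpha\geq1$, convexity gives
$\kappa(s,t)\leq(s^\alpha+t^\alpha)/2$. By \eqref{eq:contract}, the left
side of \eqref{eq:products} is then at most
$\sum_i\tau(A_i^*R^\alpha A_iC)$, and \eqref{eq:young} completes the proof.

Now let $0<\alpha<1$. Denote by $D$ the positive operator
$T\mapsto(RT+TR)/2$ on $L^2(\M,\tau)$. By concavity,
$\kappa_{R,R}\leq D^\alpha$. For the measure
$\dd\omega(v)=\pi^{-1}\sin(\pi\alpha)\,v^{\alpha-2}\dd v$ on $(0,\infty)$
and for $x\geq0$, we have
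\begin{equation}\label{eq:integrals}
 \int\frac{xv}{x+v}\dd\omega=x^\alpha,\quad
 \int\frac{xv^2}{(x+v)^2}\dd\omega=\alpha x^\alpha,\quad
 \int\frac{x^2v}{(x+v)^2}\dd\omega=(1-\alpha)x^\alpha.
\end{equation}
The first formula is a beta integral. The second follows from it by
differentiation, and the third by subtraction.

For complex numbers $y,z$, the Cauchy--Schwarz inequality gives
$\frac{xv}{x+v}|y+z|^2\leq x|y|^2+v|z|^2$. By the spectral theorem for $D$,
\[
 \ip{U+V}{vD(D+v)^{-1}(U+V)}\leq\ip U{DU}+v\ip VV
 \qquad(U,V\in L^2(\M,\tau)).
\]
We apply this to the splitting
\[
 A_iA_j^*=T_{ij}(Z_v)+T_{ij}(\one-Z_v),\qquad Z_v=v(C+v\one)^{-1}.
\]
Using \eqref{eq:contract} with $G=R$ for the first part and with $G=\one$
for the second, we get
\[
 \sum_{i,j}\ip{A_iA_j^*}{vD(D+v)^{-1}(A_iA_j^*)}
 \leq\sum_i\tau(A_i^*RA_iZ_v^2C)+v\,\tau\bigl(C^2(\one-Z_v)^2\bigr).
\]
All the terms are integrals of nonnegative functions against positive
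spectral measures, so Tonelli's theorem allows us to integrate against
$\omega$. The three formulas in \eqref{eq:integrals} give
\[
 \sum_{i,j}\ip{A_iA_j^*}{D^\alpha(A_iA_j^*)}
 \leq\alpha\sum_i\tau(A_i^*RA_iC^\alpha)+(1-\alpha)\,\tau(C^{\alpha+2}).
\]
We estimate the sum on the right by \eqref{eq:young} with $a=1$ and
$b=\alpha$. The coefficient of $\tau(R^{\alpha+2})$ becomes
$\alpha/(\alpha+1)$, and that of $\tau(C^{\alpha+2})$ becomes
$\alpha^2/(\alpha+1)+1-\alpha=1/(\alpha+1)$.
\end{proof}

Fix $A_1,\dots,A_n\in\M$. For a Hermitian matrix $Q$ over $\F$, put
\[
 R(Q)=\sum_{i,j}Q_{ij}A_iA_j^*,\qquad C(Q)=\sum_{i,j}Q_{ij}A_j^*A_i.
\]
If $Q=\xi\xi^*$ and $X=\sum_i\xi_iA_i$, these operators are $XX^*$ and
$X^*X$. In particular, they are positive for $Q\in\mathcal P_n$. The
function
\begin{equation}\label{eq:F}
 F(Q)=\tfrac12\bigl[\tau(R(Q)^q)+\tau(C(Q)^q)\bigr]
\end{equation}
is continuous on $\mathcal P_n$ and homogeneous of degree $q$, and
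$F(\xi\xi^*)=\|X\|_p^p$.

\begin{proposition}\label{prop:super}
Let $q\geq2$ and $\theta\geq1$. The function \eqref{eq:F} satisfies, for
every $B$,
\[
 \Delta_B(F^\theta)\leq h\,\theta q(\theta q-1)\,F(BB^*)^\theta.
\]
\end{proposition}
\begin{proof}
The function $P\mapsto F(BPB^*)$ is the function \eqref{eq:F} of the tuple
$A_k'=\sum_iB_{ik}A_i$. As the tuple is arbitrary, we may assume $B=I$.

Consider first $\theta=1$. Put $\alpha=q-2$, $T_{ij}=A_iA_j^*$ and
$\mathcal K=\kappa_{R,R}$, which is a positive operator. Since $|x|^q$ is of
class $C^2$, formula \eqref{eq:derivatives} gives
\[
 \frac{\mathrm d^2}{\mathrm dt^2}\Big|_{0}\tau\bigl((R+tR(Y))^q\bigr)
 =q(q-1)\ip{R(Y)}{\mathcal KR(Y)}.
\]
By Wick's formula, $\E\,\overline{Y_{ij}}Y_{kl}$ equals
$\delta_{ik}\delta_{jl}$ for $\F=\C$, and
$\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}$ for $\F=\R$. In both cases,
\begin{equation}\label{eq:wick}
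 \E\ip{R(Y)}{\mathcal KR(Y)}
 =h\sum_{i,j}\ip{T_{ij}}{\mathcal KT_{ij}}
  -\frac{h-1}2\sum_{i,j}\ip{T_{ij}-T_{ji}}{\mathcal K(T_{ij}-T_{ji})}.
\end{equation}
The last sum is nonnegative, so Lemma~\ref{lem:products} yields
\[
 \Delta_I\,\tau(R(Q)^q)
 \leq hq(q-1)\,\frac{\alpha\,\tau(R^q)+\tau(C^q)}{\alpha+1}.
\]
The transpose of $Y$ has the same law as $Y$. We may therefore apply this
bound to the tuple $(A_i^*)$, which interchanges $R$ and $C$. Averaging the
two bounds gives $\Delta_IF\leq hq(q-1)F(I)$.

Now let $\theta>1$. If $F(I)=0$, then all $A_i$ vanish and there is nothing
to prove. Otherwise, write the first derivative of $F$ at $I$ in a
Hermitian direction $P$ as $\Tr(\Lambda P)$, with $\Lambda$ Hermitian over
$\F$. By \eqref{eq:derivatives},
\[
 \Tr(\Lambda P)=\tfrac q2\bigl[\tau(R^{q-1}R(P))+\tau(C^{q-1}C(P))\bigr].
\]
This is nonnegative for $P\geq0$ and equals $qF(I)$ for $P=I$. Hence
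$\Lambda\geq0$ and $\Tr(\Lambda^2)\leq q^2F(I)^2$. The chain rule and
\eqref{eq:variance} give
\begin{align*}
 \Delta_I(F^\theta)
 &=\theta F(I)^{\theta-1}\Delta_IF
   +\theta(\theta-1)F(I)^{\theta-2}\,h\Tr(\Lambda^2)\\
 &\leq h\bigl[\theta q(q-1)+\theta(\theta-1)q^2\bigr]F(I)^\theta
 =h\,\theta q(\theta q-1)F(I)^\theta.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Put $\theta=r/p$ and $f(\xi)=\|\sum_i\xi_iA_i\|_p^r$, so that
$f(\xi)=F(\xi\xi^*)^\theta$. By Proposition~\ref{prop:super}, the function
$F^\theta$ satisfies the hypotheses of Proposition~\ref{prop:maximum} with
degree $\theta q=r/2$. Thus $N\leq\E|g_1|^rF^\theta$ on $\mathcal P_n$. At
$Q=I$, this is \eqref{eq:gaussian}.

Let $\F=\R$ and $r=p$, and let the $A_i$ be selfadjoint. If they commute,
their joint spectral measure reduces \eqref{eq:gaussian} to the identity
$\E|\sum_ig_ia_i|^p=m_p(\sum_ia_i^2)^{p/2}$ for real numbers $a_i$.
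Conversely, suppose that equality holds. Then $N-m_pF$ has a maximum, equal
to zero, at $I$. The second derivative test and Lemma~\ref{lem:harmonic}
give $\Delta_IF\geq hq(q-1)F(I)$. Here $R(Q)=C(Q)$, so the last sum in
\eqref{eq:wick} must vanish. Consequently, each commutator
$T=A_iA_j-A_jA_i$ lies in the kernel of $\kappa_{R,R}$. The function
$\kappa$ is strictly positive away from $(0,0)$, so $T=eTe$, where $e$ is
the projection onto $\ker R$. But $A_ke=0$ for all $k$, since
$A_k^2\leq R$. Hence $T=0$.
\end{proof}

\section{Comparison of signs with Gaussians}\label{sec:signs}

We use the following theorem of P\u{a}unescu, R\u{a}dulescu and Thom
\cite[Theorem~B]{PRT}. Given positive $S,T\in\M$, there is a positive Borel
measure $\mu_{S,T}$ on $[0,\|S\|]\times[0,\|T\|]\setminus\{(0,0)\}$ for
which $a+b$ is integrable and
\begin{equation}\label{eq:PRT}
 \int f(xa+yb)\dd\mu_{S,T}(a,b)=\tau(H_f(xS+yT)),\qquad
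 H_f(s)=\int_0^1\frac{1-u}uf(us)\dd u.
\end{equation}
Here $x,y\in\R$, and $f$ is any Borel function such that $f(0)=0$ and
$f(u)/u$ is locally integrable.

For matrices, the next lemma is due to Hein\"avaara \cite{Hei3,Hei}. We
derive it from \eqref{eq:PRT} by moving the origin of the plane to
infinity. A closely related measure in finite von Neumann algebras was
constructed by Dinh, Ho and Le \cite[Theorem~8]{DHL}.

\begin{lemma}\label{lem:fourth}
Let $X,A\in\M$ be selfadjoint, and let $\varphi$ be a real polynomial with
$\varphi^{(4)}\geq0$ on $[-\|X\|,\|X\|]$. Then the fourth derivative of
$t\mapsto\tau(\varphi(X+tA))$ at $t=0$ is nonnegative.
\end{lemma}
\begin{proof}
Define a linear functional $W$ on $\R[a,b]$ by letting $W(a^kb^l)$ be the
mean trace of the words with $k$ letters $X$ and $l$ letters $A$. Then
$W(\psi(xa+yb))=\tau(\psi(xX+yA))$ for every polynomial $\psi$. The
derivative in question is therefore $W(b^4\varphi^{(4)}(a))$.

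Put $c=\|X\|$, and take $L\geq\max\{1,\|A\|\}$. Let $\mu_L$ be the translate
of $\mu_{X+c\one,A+L\one}$ by the vector $(-c,-L)$. It is carried by
$[-c,c]\times[-L,\|A\|]$. With
$\mathcal E=(a+c)\partial_a+(b+L)\partial_b$, we claim that
\begin{equation}\label{eq:W}
 W(G)=G(-c,-L)+\int(\mathcal E^2+\mathcal E)G\dd\mu_L
\end{equation}
for every polynomial $G$. Indeed, $\mathcal E^2+\mathcal E$ multiplies
$(x(a+c)+y(b+L))^k$ by $k(k+1)$. For these powers with $k\geq1$,
\eqref{eq:W} is \eqref{eq:PRT} with $f(u)=u^k$. Together with the
constants, they span all polynomials.

We have
\begin{multline}\label{eq:euler}
 (\mathcal E^2+\mathcal E)G=(b+L)^2G_{bb}+2(a+c)(b+L)G_{ab}+(a+c)^2G_{aa}\\
 +2(a+c)G_a+2(b+L)G_b.
\end{multline}
Since $(a+c)+(b+L)$ is integrable, the right side of \eqref{eq:W} is
continuous for $C^2$ convergence on compact sets. Polynomials are dense in
this topology. Hence $W$ has a unique continuous extension to $C^2(\R^2)$,
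and \eqref{eq:W} holds for this extension and every admissible $L$.

Take $G(a,b)=\max\{b,0\}^4\varphi^{(4)}(a)$. The expression
\eqref{eq:euler} vanishes for $b\leq0$. On $[-c,c]\times[0,\|A\|]$, its
first term is nonnegative, and the sum of the other terms is bounded in
absolute value by $ML$, with $M$ independent of $L$. Thus
$W(G)\geq-ML\,\mu_L(\{b\geq0\})$. To estimate this mass, let $f$ be the
indicator function of $[L,\infty)$. Then $H_f(s)=0$ for $0\leq s\leq L$,
while
\[
 H_f(s)=\int_{L/s}^1\frac{1-u}u\dd u\leq\frac{(s-L)^2}{L^2}\qquad(s>L).
\]
By \eqref{eq:PRT},
$\mu_L(\{b\geq0\})=\tau(H_f(A+L\one))\leq\|A\|^2/L^2$. Letting
$L\to\infty$, we obtain $W(G)\geq0$.

Replacing $A$ by $-A$ composes $W$ with the reflection $b\mapsto-b$. So $W$
is also nonnegative on $G(a,-b)$. The lemma follows, since
$G(a,b)+G(a,-b)=b^4\varphi^{(4)}(a)$.
\end{proof}

\begin{proposition}\label{prop:signs}
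Let $p\geq3$ and $A_1,\dots,A_n\in\M$. Then
\[
 \E\Bigl\|\sum_i\xi_iA_i\Bigr\|_p^p\leq\E\Bigl\|\sum_ig_iA_i\Bigr\|_p^p
\]
if the $\xi_i$ are Rademacher and the $g_i$ are real Gaussian, or if the
$\xi_i$ are Steinhaus and the $g_i$ are complex Gaussian.
\end{proposition}
\begin{proof}
We first show that, for $X,A\in\M$, the function
\begin{equation}\label{eq:convex}
 u\longmapsto\|X+\sqrt u\,A\|_p^p+\|X-\sqrt u\,A\|_p^p
\end{equation}
is convex on $[0,\infty)$. By \eqref{eq:dilation}, we may assume that $X$
and $A$ are selfadjoint. Fix $t_0>0$, and let $J$ be the interval
$|x|\leq\|X\|+t_0\|A\|$. The second derivative of $|x|^p$ is convex, so its
Bernstein polynomials on $J$ are convex on $J$. Integrating them twice, we
approximate $|x|^p$ uniformly on $J$ by polynomials $\varphi$ with
$\varphi^{(4)}\geq0$ on $J$.

For such a $\varphi$, put
$\psi(t)=\tau(\varphi(X+tA))+\tau(\varphi(X-tA))$. Lemma~\ref{lem:fourth},
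applied at the points $X\pm tA$, shows that $\psi^{(4)}\geq0$ on
$[-t_0,t_0]$. Since $\psi$ is even, $\psi'''\geq0$ on $[0,t_0]$. For
$u=t^2$ with $0<t\leq t_0$, it follows that
\[
 \frac{\mathrm d^2}{\mathrm du^2}\psi(\sqrt u)
 =\frac{t\psi''(t)-\psi'(t)}{4t^3}
 =\frac1{4t^3}\int_0^ts\,\psi'''(s)\dd s\geq0.
\]
Convexity survives the uniform limit, which proves the assertion about
\eqref{eq:convex}.

In both cases, $g_i$ has the law of $|g_i|\xi_i$ with independent factors,
and $\xi_i$ is symmetric. Averaging \eqref{eq:convex} with $A=\xi_iA_i$, we
see that $u\mapsto\E\|X+\sqrt u\,\xi_iA_i\|_p^p$ is convex for fixed $X$.
Since $\E|g_i|^2=1$, Jensen's inequality gives
$\E\|X+\xi_iA_i\|_p^p\leq\E\|X+g_iA_i\|_p^p$. We now replace the variables
one at a time, conditioning on the others.
\end{proof}

\section{Exponents between two and four}\label{sec:small}

In this range we integrate by parts once. We need the scalar inequality
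\begin{equation}\label{eq:scalar}
 \frac{s^{\beta+1}-t^{\beta+1}}{s-t}\leq s^\beta+t^\beta
 \qquad(s,t\geq0,\ 0<\beta\leq1).
\end{equation}
For $s>t$ it is equivalent to $s^\beta t\leq st^\beta$, and for $s=t$ it is
understood by continuity. We also use that $x^\beta$ is operator monotone
and operator concave on $[0,\infty)$ for $0<\beta\leq1$.

\begin{proposition}\label{prop:small}
Let $2<p\leq4$ and $X=\sum_i\xi_iA_i$. Then
\[
 \E\|X\|_p^p\leq c\,\frac{\tau(R^q)+\tau(C^q)}2,
\]
where $c=2$ for Steinhaus coefficients and $c=\max\{2,p-1\}$ for Rademacher
coefficients.
\end{proposition}
\begin{proof}
Suppose first that the $\xi_i$ are Steinhaus. If $\eta$ is uniform on the
unit disc, then
\[
 \E\bigl[\bar\xi_i\,P(\xi_i,\bar\xi_i)\bigr]
 =\E\bigl[(\partial_zP)(\eta,\bar\eta)\bigr]
\]
for every polynomial $P(z,\bar z)$, as one checks on monomials. Let $X_i$
be obtained from $X$ by replacing $\xi_i$ with an independent copy of
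$\eta$. Since
$\tau((X^*X)^{k+1})=\sum_i\bar\xi_i\,\tau(A_i^*(XX^*)^kX)$, we get
\[
 \E\,\tau\bigl((X^*X)^{k+1}\bigr)
 =\sum_i\sum_{l=0}^k\E\,\tau\bigl(A_i^*(X_iX_i^*)^lA_i(X_i^*X_i)^{k-l}\bigr).
\]
In other words,
\[
 \E\,\tau(\psi(X^*X))
 =\sum_i\E\ip{A_i}{\psi^{[1]}_{X_iX_i^*,\,X_i^*X_i}A_i}
\]
for every polynomial $\psi$ with $\psi(0)=0$. The operators are uniformly
bounded, so $C^1$ approximation extends this identity to $\psi(x)=x^q$. By
\eqref{eq:scalar} with $\beta=q-1$,
\[
 \E\|X\|_p^p\leq\sum_i\Bigl[\tau\bigl(A_iA_i^*\,\E(X_iX_i^*)^{q-1}\bigr)
 +\tau\bigl(A_i^*A_i\,\E(X_i^*X_i)^{q-1}\bigr)\Bigr].
\]
Now $\E X_iX_i^*\leq R$ and $\E X_i^*X_i\leq C$. Operator concavity and
monotonicity give $\E(X_iX_i^*)^{q-1}\leq R^{q-1}$ and
$\E(X_i^*X_i)^{q-1}\leq C^{q-1}$. The right side is thus at most
$\tau(R^q)+\tau(C^q)$.

For Rademacher coefficients, \eqref{eq:dilation} allows us to assume that
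the $A_i$ are selfadjoint, so that $R=C$. Put $\beta=p-2$ and
$f(x)=|x|^\beta x$. Then
\begin{equation}\label{eq:real-scalar}
 f^{[1]}(x,y)\leq\tfrac c2\bigl(|x|^\beta+|y|^\beta\bigr)\qquad(x,y\in\R).
\end{equation}
For $\beta\geq1$, this follows from the convexity of
$f'=(p-1)|x|^\beta$. For $\beta\leq1$ and $xy\geq0$, it is
\eqref{eq:scalar}. For $xy<0$, the left side is a weighted mean of
$|x|^\beta$ and $|y|^\beta$.

Let $\eta$ now be uniform on $[-1,1]$, and define $X_i$ as before. We have
$\E[\xi_iP(\xi_i)]=\E P'(\eta)$ for every polynomial $P$. Using polynomial
approximation again, and then \eqref{eq:real-scalar}, we obtain
\[
 \E\|X\|_p^p=\sum_i\E\bigl[\xi_i\,\tau(A_if(X))\bigr]
 =\sum_i\E\ip{A_i}{f^{[1]}_{X_i,X_i}A_i}
 \leq c\sum_i\tau\bigl(A_i^2\,\E|X_i|^\beta\bigr).
\]
Since $\beta/2\leq1$ and $\E X_i^2\leq R$, we have
$\E|X_i|^\beta\leq R^{\beta/2}$. The last expression is therefore at most
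$c\,\tau(R^q)$.
\end{proof}

\section{Proof of Theorem A}\label{sec:proof}

Replacing each $A_i$ by $k$ copies of $A_i/\sqrt k$ does not change $R$ or
$C$. It replaces each coefficient by a normalized sum of $k$ independent
copies. For Rademacher and Steinhaus variables, these sums converge in law
to real and complex Gaussians, respectively, and their moments of every
order are bounded. Hence any upper bound for Rademacher or Steinhaus
coefficients passes to the corresponding Gaussian coefficients.

For $2<p\leq4$, the upper bounds in Theorem~\ref{thm:A} now follow from
Proposition~\ref{prop:small}. For $p\geq4$, they follow from
Theorem~\ref{thm:B} with $r=p$ and from Proposition~\ref{prop:signs},
because the $p$th absolute moment of a standard complex Gaussian is
$\Gamma(1+p/2)$. This number is at most $2$ for $2<p\leq4$ and at least $2$
for $p\geq4$. All these bounds were proved with the arithmetic mean of
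$\tau(R^q)$ and $\tau(C^q)$.

Two families give the lower bounds. First, take $\M=\C$ and
$A_1=\dots=A_n=n^{-1/2}$. Letting $n\to\infty$, we get $K_p\geq m_p$ for
real coefficients and $K_p\geq\Gamma(1+p/2)$ for complex coefficients.

Second, combine the usual row and column examples by taking
\begin{equation}\label{eq:star}
 A_i=e_{0i}+e_{i0}\in M_{n+1}(\C)\qquad(1\leq i\leq n).
\end{equation}
By homogeneity, we may use the unnormalized trace. Here
$R=C=\operatorname{diag}(n,1,\dots,1)$. The matrix $X=\sum_i\xi_iA_i$ has
two singular values equal to $(\sum_i|\xi_i|^2)^{1/2}$, and its other
singular values vanish. By Jensen's inequality,
\[
 \E\Tr|X|^p=2\,\E\Bigl(\sum_i|\xi_i|^2\Bigr)^q\geq2n^q,
 \qquad \Tr R^q=n^q+n.
\]
Since $q>1$, letting $n\to\infty$ gives $K_p\geq2$ for all four laws. This
completes the proof of Theorem~\ref{thm:A}.\qed

\medskip
We record two consequences. For $1<p<2$, the Khintchine inequality is
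stated in terms of the norm
\[
 \|(A_i)\|_{+,p}=\inf\Bigl\{
 \Bigl\|\Bigl(\sum_iU_iU_i^*\Bigr)^{1/2}\Bigr\|_p
 +\Bigl\|\Bigl(\sum_iV_i^*V_i\Bigr)^{1/2}\Bigr\|_p\Bigr\},
\]
where the infimum runs over the decompositions $A_i=U_i+V_i$ in
$L^p(\M,\tau)$. Under the pairing $\sum_i\tau(Z_i^*A_i)$, it is dual to the
maximum of the row and column norms for the conjugate exponent $p'$
\cite{LPP}.

\begin{corollary}\label{cor:consequences}
\textup{(i)} For $p\geq4$ and Rademacher or real Gaussian coefficients,
\[
 \Bigl(\E\Bigl\|\sum_i\xi_iA_i\Bigr\|_p^p\Bigr)^{1/p}
 \leq m_p^{1/p}\Bigl(\sum_i\|A_i\|_p^2\Bigr)^{1/2}.
\]
\textup{(ii)} For complex coefficients and $4/3\leq p<2$, and for real
coefficients and $3/2\leq p<2$,
\[
 \|(A_i)\|_{+,p}\leq2^{1-1/p}
 \Bigl(\E\Bigl\|\sum_i\xi_iA_i\Bigr\|_p^p\Bigr)^{1/p}.
\]
Both constants are optimal.
\end{corollary}
\begin{proof}
The triangle inequality in $L^q$ bounds $\|R\|_q$ and $\|C\|_q$ by
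$\sum_i\|A_i\|_p^2$. Thus (i) follows from Theorem~\ref{thm:A}, and the
scalar example shows that it is optimal.

In (ii) we have $K_{p'}=2$. Let $(Z_i)$ be a tuple in $\M$ whose row and
column norms for $p'$ are at most one. H\"older's inequality gives
\[
 \Bigl|\sum_i\tau(Z_i^*A_i)\Bigr|
 =\Bigl|\E\,\tau\Bigl(\Bigl(\sum_i\xi_iZ_i\Bigr)^*\sum_j\xi_jA_j\Bigr)\Bigr|
 \leq2^{1/p'}\Bigl(\E\Bigl\|\sum_i\xi_iA_i\Bigr\|_p^p\Bigr)^{1/p}.
\]
Duality proves the inequality. For the tuple \eqref{eq:star}, Jensen's
inequality now gives $\E\Tr|X|^p\leq2n^{p/2}$. Pairing the tuple with
itself gives $\|(A_i)\|_{+,p}\geq2n\,(n^{p'/2}+n)^{-1/p'}$. As
$n\to\infty$, these estimates show that $2^{1-1/p}$ cannot be lowered.
\end{proof}

The tuple \eqref{eq:star} also shows why the maximum principle does not
settle the real case for $3<p<4$. With $\F=\R$ and the unnormalized trace,
it has
\[
 F(I)=n^q+n,\qquad \Delta_IF=q(q-1)\bigl(2n^{q-1}+n^2+n\bigr).
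\]
So \eqref{eq:super} fails for large $n$ whenever $1<q<2$. Whether
$K_p=\max\{2,m_p\}$ for real coefficients in the remaining interval is left
open.

\begin{thebibliography}{99}

\bibitem{BL} J.~Bergh and J.~L\"ofstr\"om, \emph{Interpolation spaces. An
introduction}, Springer, 1976.

\bibitem{BMV} D.~Bessis, P.~Moussa and M.~Villani, \emph{Monotonic
converging variational approximations to the functional integrals in
quantum statistical mechanics}, J. Math. Phys. \textbf{16} (1975),
2318--2325.

\bibitem{Buc1} A.~Buchholz, \emph{Operator Khintchine inequality in
non-commutative probability}, Math. Ann. \textbf{319} (2001), 1--16.

\bibitem{Buc2} A.~Buchholz, \emph{Optimal constants in Khintchine type
inequalities for fermions, Rademachers and $q$-Gaussian operators}, Bull.
Pol. Acad. Sci. Math. \textbf{53} (2005), 315--321.

\bibitem{DHL} T.~H.~Dinh, M.~T.~Ho and C.~T.~Le, \emph{The corrected BMV
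conjecture and centrality in finite von Neumann algebras},
arXiv:2612.04952.

\bibitem{Eat} M.~L.~Eaton, \emph{A note on symmetric Bernoulli random
variables}, Ann. Math. Statist. \textbf{41} (1970), 1223--1226.

\bibitem{Fur} H.~Furstenberg, \emph{A Poisson formula for semi-simple Lie
groups}, Ann. of Math. (2) \textbf{77} (1963), 335--386.

\bibitem{Haa} U.~Haagerup, \emph{The best constants in the Khintchine
inequality}, Studia Math. \textbf{70} (1981), 231--283.

\bibitem{HM} U.~Haagerup and M.~Musat, \emph{On the best constants in
noncommutative Khintchine-type inequalities}, J. Funct. Anal. \textbf{250}
(2007), 588--624.

\bibitem{Hei3} O.~Hein\"avaara, \emph{Planes in Schatten-3}, preprint, 2022.

\bibitem{Hei} O.~Hein\"avaara, \emph{Tracial joint spectral measures},
Invent. Math. \textbf{239} (2025), 505--526.

\bibitem{LO} R.~Lata\l a and K.~Oleszkiewicz, \emph{Gaussian measures of
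dilatations of convex symmetric sets}, Ann. Probab. \textbf{27} (1999),
1922--1938.

\bibitem{LP} F.~Lust-Piquard, \emph{In\'egalit\'es de Khintchine dans $C_p$
$(1<p<\infty)$}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{303} (1986),
289--292.

\bibitem{LPP} F.~Lust-Piquard and G.~Pisier, \emph{Non commutative
Khintchine and Paley inequalities}, Ark. Mat. \textbf{29} (1991), 241--260.

\bibitem{MJCFT} L.~Mackey, M.~I.~Jordan, R.~Y.~Chen, B.~Farrell and
J.~A.~Tropp, \emph{Matrix concentration inequalities via the method of
exchangeable pairs}, Ann. Probab. \textbf{42} (2014), 906--945.

\bibitem{McC} C.~A.~McCarthy, \emph{$c_p$}, Israel J. Math. \textbf{5}
(1967), 249--271.

\bibitem{PRT} L.~P\u{a}unescu, F.~R\u{a}dulescu and A.~Thom, \emph{The
Bessis--Moussa--Villani conjecture in finite von Neumann algebras},
arXiv:2611.23122.

\bibitem{Stahl} H.~R.~Stahl, \emph{Proof of the BMV conjecture}, Acta Math.
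\textbf{211} (2013), 255--290.

\bibitem{TJ} N.~Tomczak-Jaegermann, \emph{The moduli of smoothness and
convexity and the Rademacher averages of trace classes $S_p$
$(1\leq p<\infty)$}, Studia Math. \textbf{50} (1974), 163--182.

\bibitem{Whi} P.~Whittle, \emph{Bounds for the moments of linear and
quadratic forms in independent variables}, Theory Probab. Appl. \textbf{5}
(1960), 302--305.

\end{thebibliography}
\end{document}
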